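\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}\newcommand{\cO}{\mathcal O}\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}\newcommand{\cG}{\mathcal G}\newcommand{\m}{\mathfrak m}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\SL}{\mathrm{SL}}\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}\newcommand{\Spin}{\mathrm{Spin}}\newcommand{\Fr}{\mathrm{Frob}}
\newcommand{\rb}{\bar r}\newcommand{\vb}{\bar\varrho}\newcommand{\br}{\mathbf r}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\End}{End}

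\title{The weight part of Serre's conjecture for torsion classes over $\Q$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For odd $n$, we prove Herzig's conjecture on the Serre weights of a mod $p$ Hecke eigenclass for $\GL_n/\Q$ whose Galois representation has large image and is tame and sufficiently generic at $p$, under a condition on the level. No lift to characteristic $0$ is assumed, and the given class may have any weight.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The weight part of Serre's conjecture}
Let $Y(N)$ be the locally symmetric space for $\GL_n/\Q$ of principal level $N$, with $p\nmid N$. A \emph{Serre weight} is an irreducible $\overline\F_p$-representation $\sigma$ of $\GL_n(\F_p)$. By Scholze \cite{Sch}, each Hecke eigenclass in $H^*(Y(N),\sigma)$ has a Galois representation $\rb:G_\Q\to\GL_n(\overline\F_p)$. Let $W(\rb)$ be the set of $\sigma$ in which $\rb$ occurs for some $N$. Following work of Ash, Doud, Pollack and Sinnott (see \cite{ADP}), Herzig \cite{Her} conjectured that if $\bar\rho=\rb|_{G_{\Q_p}}$ is tame, then the regular weights in $W(\rb)$ form an explicit set $W^?(\bar\rho)$. For $n>2$ this is mainly a statement about torsion, since a typical $\rb$ is not known to come from any automorphic representation.

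\subsection{Results}
The analogue for definite unitary groups was proved by Le, Le Hung, Levin and Morra \cite{LLLM} when $\bar\rho$ is \emph{super generic}, meaning that its inertial weights avoid the zeros mod $p$ of a polynomial depending only on $n$. For more recent progress see \cite{BLL} in dimension three and \cite{BGK} on weight elimination. For $\GL_n$ itself, the closest result is due to Le and Le Hung \cite{LL}. They treat CM fields with enough places above $p$, and they assume that $\rb$ is the reduction of a suitable cuspidal automorphic representation. Their paper leaves open both the case of $\Q$ and the removal of this lift. We do both in odd dimension.

\begin{thm}[see Theorem \ref{thm:main}]\label{thm:intro}
Let $n\ge3$ be odd and $p>2n^3$. Let $\rb$ be attached to an eigenclass in $H^*(Y(N),\sigma_0)$ for some Serre weight $\sigma_0$. Assume that
\begin{itemize}
\item $\rb(G_{\Q^{\rm ab}})$ is conjugate to $\SL_n(\F')$ for a finite field $\F'$;
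\item every prime $q\mid N$ has order $>n^2$ modulo $p$ and satisfies $H^2(G_{\Q_q},\ad\rb)=0$; and
\item $\bar\rho$ is tame and super generic.
\end{itemize}
Then $W(\rb)=W^?(\bar\rho)$.
\end{thm}

\begin{rmk}\mbox{}
\begin{enumerate}
\item We say that $\rb$ has \emph{large image} if the first condition holds, and that $N$ is \emph{admissible} if the second does. Large image excludes self-dual $\rb$. Admissibility is needed only for the inclusion $W^?(\bar\rho)\subset W(\rb)$.
\item We do not treat even $n$. There two of the Euler characteristics in \eqref{eq:chi} have opposite signs, and our description of the cuspidal Hecke algebra fails.
\item The genericity hypothesis is inherited from \cite{LLLM,LL}. The main new ingredient, Theorem \ref{thm:conc}, assumes nothing about $\bar\rho$.
\item Like the construction of $\rb$ in \cite{Sch}, the proof uses Arthur's classification \cite{Art} for $\Sp_{2n}$.
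\end{enumerate}
\end{rmk}

\subsection{Methods}
The method of \cite{LL} produces all predicted weights once a Calegari--Geraghty patched complex \cite{CG} has one nonzero Euler characteristic. The automorphic lift supplies this. We work instead over a cyclic field $F$ of degree $p$ in which $p$ splits, and proceed in three steps.
\begin{enumerate}
\item (Eisenstein congruences) We place the patched complex in the boundary of a Hilbert--Siegel variety, shifted so that it crosses the middle degree. By the vanishing theorem of \cite{YZ}, this forces congruences with cusp forms. After a generic twist, their Hecke algebra is a quotient of the degree $0$ part of a graded polynomial ring of the same dimension.
\item (Concentration and multiplicity one) The Galois action through the spin representation splits the middle cohomology into consecutive graded pieces of a single module. Only the two extreme pieces see the boundary, so the others are Cohen--Macaulay. There are exactly enough of them to force the module to be free. This computes the boundary, hence the patched complex.
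\item (Descent) The patched module has rank prime to $p$. We deduce that its Tate cohomology for $\Gal(F/\Q)$ is nonzero, and Smith theory gives classes over $\Q$.
\end{enumerate}

Several ideas are borrowed. The use of the boundary comes from \cite{HLTT,Sch}, and degree shifting by ordinary parts from \cite{ten,CN,Hev}. The graded algebra in (1) is a form of Ribet's method as developed in \cite{BC09,WE}, and shrinking Selmer groups by twisting is in the spirit of \cite{MR}. Step (2) uses a weighted local version of a Horrocks-type criterion on products of projective spaces \cite{BM}, and an argument of Nekov\'a\v r \cite{Nek}. Manning \cite{Man} also identifies a patched module from its Cohen--Macaulay properties. Smith theory in this setting is due to Treumann and Venkatesh \cite{TV}.

\subsection{Notation}
The coefficient ring $\cO$ is finite over $\Z_p$ and sufficiently large, with uniformizer $\varpi$ and residue field $\F$. Frobenius elements are arithmetic. The cyclotomic character $\epsilon$ has Hodge--Tate weight $1$, reduction $\omega$ and pro-$p$ part $\langle\epsilon\rangle$. Put $\eta=(n-1,\dots,0)$ and
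\[
n=2k+1,\qquad \delta=n(k+1),\qquad d=p\delta,\qquad q_0=pk(k+1),\qquad \ell_0=p(k+1)-1 .
\]
Thus $2q_0+\ell_0=d-1$. The \emph{amplitude} of a perfect complex over a local ring is the smallest interval containing the degrees of the nonzero terms of its minimal representative. We write MCM for maximal Cohen--Macaulay. The \emph{acyclicity lemma} says that a complex $L_c\to\dots\to L_0$ of MCM modules is a resolution if its higher homology is supported in codimension $\ge c$, and is exact if all its homology is supported in codimension $>c$.

\section{Preliminaries}

\subsection{Commutative algebra lemmas}
Let $R$ be a complete Noetherian local ring. Take variables $x_1,\dots,x_\alpha$ of degree $1$ or $2$ and $y_1,\dots,y_\beta$ of degree $-1$ or $-2$. Write $R\{x,y\}$ for the base change of $R[x,y]$ to the completion of its degree $0$ part. Let $I$ be the ideal of that part generated by the nonconstant monomials.

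In this subsection $A=R_0\{x,y\}$ with $R_0$ regular, and there are at least two variables of each of the degrees $1$ and $-1$. Put
\[
a=\textstyle\sum\deg x_i,\qquad b=-\sum\deg y_j,\qquad c=\alpha+\beta-1 .
\]
Then $A_0$ is normal and Cohen--Macaulay of dimension $\dim R_0+c$, with dualizing module $\Omega=A_{b-a}$. The map $\Spec A\to\Spec A_0$ is a $\mathbb G_m$-torsor wherever a product of variables of degrees $1$ and $-1$ is invertible. The complement of this locus has codimension $\ge2$ on both sides.

\begin{lemma}[cf.\ \cite{VdB}]\label{lem:ext}
For $-a\le i\le b$ and $j>0$, the group $\Ext^j_{A_0}(A_i,\Omega)$ vanishes, except that $\Ext^{\beta-1}(A_{-a},\Omega)\cong R_0\cong\Ext^{\alpha-1}(A_b,\Omega)$.
\end{lemma}
\begin{proof}
By Mayer--Vietoris, $H^j_{\m_{A_0}}(A)=H^j_{(\m_{R_0},x)}(A)\oplus H^j_{(\m_{R_0},y)}(A)$ for $j<\dim A_0$. The first summand is nonzero only for $j=\dim R_0+\alpha$. It lives in degrees $\le-a$, and in degree $-a$ it is the top local cohomology of $R_0$. The second summand is symmetric. Apply local duality.
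\end{proof}

\begin{lemma}\label{lem:window}
Let $\cN$ be a finitely generated reflexive graded $A$-module. If $\cN_i$ is MCM over $A_0$ for $-a<i<b$, then $\cN\cong A^e$ for some $e$.
\end{lemma}
\begin{proof}
Assume $\cN\ne0$. For $0<i<b$, the degree $i$ part of the Koszul complex $K(x,\cN)$ has MCM terms and length $\alpha<c$. It is exact off $V(I)$, which has codimension $c$, so it is exact. Thus $\cN_i\subset(x)\cN$. Similarly $\cN_i\subset(y)\cN$ for $-a<i<0$.

Tensor together the Koszul resolutions of the ideals $(x)$ and $(y)$ to get a free resolution of $A/(x)(y)$ of length $c$. Its generators have degrees in $(-b,a)$. Tensoring with $\cN$ and taking degree $0$ gives a complex of MCM modules
\[
\cN_{b-a}=L_c\to\dots\to L_0=\cN_0
\]
which is exact off $V(I)$. It therefore resolves $E(\cN)=(\cN/(x)(y)\cN)_0$. This $R_0$-module has depth $\ge\dim R_0$, so it is free. If it were zero, every element of $\cN'=\bigoplus_{-a<i<b}\cN_i$ would be a sum of variables times elements of $\cN'$. Iterating $a+b$ times would give $\cN'=I\cN'$, hence $\cN=0$. So $E(\cN)\neq0$.

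By reflexivity, $\Hom_{A_0}(\cN_{b-a},\Omega)=\Hom_A(\cN,A)_0$. Dualizing $L_\bullet$ gives a surjection
\[
\Hom_A(\cN,A)_0\to\Ext^c_{A_0}(E(\cN),\Omega)\cong\Hom_{R_0}(E(\cN),R_0),
\]
natural in $\cN$. By naturality and the case $\cN=A$, it sends $f$ to a fixed unit times $E(f)$. Hence some graded map $\cN\to A$ is surjective. Split it off and induct on the rank.
\end{proof}

\begin{lemma}\label{lem:rank}
Let $\Theta$ be a group of order $p>n$, and $X$ a finite-dimensional representation of $\Theta$ over a field $\kappa$ of characteristic $p$. Let $R$ be an equivariant quotient of $\kappa[[X]]$. Suppose that $z_1,\dots,z_n\in R$ are invariant, that $R$ is flat over $\kappa[z]/(z_1^p,\dots,z_n^p)$, and that $R/(z)$ is regular of dimension $\dim X-n$. Let $M$ be a finite free $R$-module with a semilinear $\Theta$-action. If $M/(z)$ is free over $\kappa[\Theta]$, then $p$ divides the rank of $M$.
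\end{lemma}
\begin{proof}
By flatness, lifts $\tilde z_i$ of the $z_i$ generate the kernel of $\kappa[[X]]\to R/(z)$. For $j\le p$, the module $M_j=M/(z_1^j,\dots,z_n^j)$ is free over $\kappa[[X]]/(\tilde z_1^j,\dots,\tilde z_n^j)$. It is also free over $\kappa[\Theta]$, being an extension of copies of $M_1$. So the Koszul complex $K_j=K(X,M_j)$ has no Tate cohomology.

The homology of $K_j$ lies in degrees $[0,n]$, and $H_0=M\otimes_R\kappa$. The map $K_{j+1}\to K_j$ is the identity on $H_0$ and zero on higher homology. A composite of $n$ such maps vanishes on $\tau_{\ge1}$ in the derived category of $\kappa[\Theta]$. Thus $K_{n+1}\to K_1$ factors through $M\otimes_R\kappa$, which is then a direct summand of $K_1$. It has no Tate cohomology, so it is free over $\kappa[\Theta]$.
\end{proof}

\subsection{Spin representations}
Let $\mathbf G=\SO_{2n+1}^p$. Let $\Spin$ be the outer tensor product of the spin representations of its simply connected cover; it has dimension $2^{np}$. Squares and commutators of elements of $\mathbf G$ act on it canonically.

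\begin{lemma}\label{lem:spin}
Work over an algebraically closed field of characteristic $\ne2$.
\begin{enumerate}
\item A closed subgroup of $\mathbf G$ which contains a maximal torus and is irreducible on each standard representation equals $\mathbf G$.
\item In characteristic $0$, let $\rho:\Gamma\to\mathbf G$ have dense image, and let $H$ be a finite-dimensional representation of $\Gamma$. Suppose that for all $g\in\Gamma$, the characteristic polynomial of $\rho(g)^2$ on $\Spin$ kills $g^2$ on $H$. Then $H\cong\Spin\otimes E$, with commutators acting through their canonical action on $\Spin$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The identity component is a product of subgroups of full rank. By Clifford's theorem each is reductive, and irreducible because the weight $0$ occurs once. Irreducibility forces it to have a short root, and its Weyl group to connect every other short root to one that it has. So it contains all short root subgroups, and these generate.

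(2) Let $\mathbf H$ be the closure of $\Gamma$ in $\GL(H)\times\mathbf G$, and $\mathbf K$ the kernel of $\mathbf H\to\mathbf G$. The hypothesis holds on $\mathbf H$, so squares in $\mathbf K$ are unipotent and $\mathbf K^\circ$ is the unipotent radical. A Levi subgroup has only weights $(\pm\frac12,\dots,\pm\frac12)$ on $H$, so $H$ is a multiple of $\Spin$ for it. The weights of $\operatorname{Lie}\mathbf K\subset\End H$ then lie in the root lattice. If $\mathbf K^\circ\ne1$, some unipotent $u\ne1$ therefore commutes with a maximal torus. For general $t$ in that torus, $(tu)^2$ satisfies a separable polynomial, which is absurd. So $\mathbf K$ is finite of exponent $2$. It is central in $\mathbf H=\mathbf H^\circ\mathbf K$, and the claim follows.
\end{proof}

\subsection{Types and Serre weights}
We recall what we need from \cite[\S\S2--3]{LL}. Let $\bar\rho$ be a finite tuple of $n$-dimensional representations of $G_{\Q_p}$, and $\Gamma$ the corresponding power of $\GL_n(\F_p)$. A tame inertial type $\tau$ has a Deligne--Lusztig representation $V(\tau)$ of $\Gamma$ and a potentially semistable lifting ring $R^\tau$ of weight $\eta$. Let $R^t$ be the completed tensor product, over the tuple, of the reduced unions of all such rings. A minimal prime in characteristic $p$ \emph{comes from} $\sigma$ if it lies over the component of the Emerton--Gee stack labelled by $\sigma$.

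The axioms of \cite[\S3.1]{LL} ask for a perfect complex $C_\infty$ of $S_\infty[\Gamma]$-modules, an algebra $\T_\infty$ of endomorphisms, and a surjection $R^p\widehat\otimes R^t\to\T_\infty^{\rm red}$ with $R^p$ flat and equidimensional. For every lattice $V\subset V(\tau)$, the complex $C_\infty(V)$ must be supported on $R^p\widehat\otimes R^\tau$.

\begin{thm}[\cite{LL}]\label{thm:LL}
There is a nonzero integral polynomial $P$, depending only on $n$, such that the following hold if $\bar\rho$ is tame and $P$-generic and $C_\infty$ satisfies the axioms.
\begin{enumerate}
\item If $R^\tau\ne0$, then it is geometrically integral, $V(\tau)$ is irreducible, and the reduction of $V(\tau)$ has an outer Jordan--H\"older factor in $W^?(\bar\rho)$. Every $\sigma\in W^?(\bar\rho)$ is an outer factor for some $\tau$.
\item Let $\sigma\in W^?(\bar\rho)$ be an outer factor for $\tau$. It has multiplicity one. The ring $R^\tau/\varpi$ has primes coming from $\sigma$ and is reduced at them. For every other factor $\sigma'$, the complex $C_\infty(\sigma')$ vanishes at all primes coming from $\sigma$.
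\item $C_\infty(\sigma)=0$ for $\sigma\notin W^?(\bar\rho)$.
\item If some $C_\infty(\sigma)$ has nonzero Euler characteristic at a prime coming from $\sigma$, then $C_\infty(\sigma')\ne0$ for all $\sigma'\in W^?(\bar\rho)$.
\end{enumerate}
\end{thm}

\section{Patching over a field of degree $p$}\label{sec:patch}

\subsection{Setup}\label{sec:setup}
For a totally real field $F$, put $Y_F(K)=\GL_n(F)\backslash\GL_n(\mathbb A_F)/KK_\infty\mathbb R_{>0}$, with $K_\infty$ maximal compact. Its Hecke algebras carry Galois determinants modulo a nilpotent ideal of bounded exponent \cite[\S V.4]{Sch}. The cohomology of its boundary vanishes at maximal ideals with irreducible Galois representation \cite[\S4]{NT}.

In this section $n\geq 3$ is odd, $p>2n^3$, and $\rb$ has large image and occurs over $\Q$ at a level $N$ prime to $p$. Complex conjugation has trace $\pm1$ under $\rb$ by \cite{CLH}. Its determinant is $(-1)^k$ because $-1\in K_\infty$, so the trace is $1$.

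Choose a prime $\ell\equiv1\pmod{p^2}$, prime to $N$, such that $\rb(\Fr_\ell)$ has distinct eigenvalues and all primes dividing $Np$ are $p^2$-th powers modulo $\ell$. This is possible since $\SL_n(\F')$ is perfect. Let $F\subset F_2\subset\Q(\zeta_\ell)$ have degrees $p$ and $p^2$. Put $\Theta=\Gal(F/\Q)$, and let $\lambda$ be the place of $F$ above $\ell$.

The $n$-th powers in the image of $\rb$ are scalar multiples of elements of $\SL_n(\F')$. So there is $\gamma\in G_{F_2}$ with $\rb(\gamma)$ scalar and $\omega(\gamma)$ of order $>n^2$. Take a large prime $h$. Choose a prime $\ell'\equiv1\pmod h$ whose Frobenius in $F_2(\rb,\zeta_p)$ is $\gamma$, such that no prime dividing $Np\ell$ is an $h$-th power modulo $\ell'$. \emph{Twist $\rb$ by a character of order $h$ and conductor $\ell'$, and replace $N$ by $N\ell'$.} This preserves $W(\rb)$, $W^?(\bar\rho)$ and admissibility, and it makes the level neat.

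Let $S$ and $S_p$ be the sets of places of $F$ above $Np\ell$ and $p$. Put
\[
\vb=\rb\otimes\omega,\qquad \bar\br=\vb\oplus1\oplus\vb^\vee .
\]
Call $g$ \emph{separating} if its eigenvalues on these three blocks are disjoint. For $h$ large, the following hold.
\begin{enumerate}
\item[(a)] For $v\in S$, the group $G_v$ contains a separating element $\phi_v$. Between Jordan--H\"older factors of different blocks of $\bar\br|_{G_v}$, the groups $\Ext^0$ and $\Ext^2$ vanish, and so does $\Ext^1$ if $v\nmid p$.
\item[(b)] For $v\in S_p$, we may take $\phi_v$ to be a Frobenius lift with $\epsilon(\phi_v)=1$. Neither $\det\vb(\phi_v)$ nor $\det\vb^\vee(\phi_v)$ is the product of any other $n$ eigenvalues of $\bar\br(\phi_v)$.
\item[(c)] Some $g_0\in G_{F(\zeta_{p^\infty})}$ has $2n+1$ distinct eigenvalues on $\bar\br$.
\item[(d)] For infinitely many primes $q$ split in $F$, no ratio of eigenvalues of $\bar\br(\Fr_q)$ equals $q$.
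\end{enumerate}
For (c) and (d), multiply a regular element of $G_{\Q^{\rm ab}}$, respectively $\gamma$, by a suitable inertia element at $\ell'$. Inertia at $\ell'$ acts by scalars in every deformation of $\rb|_{G_F}$, and any $g$ becomes separating after multiplication by a suitable inertia element. Hence the traces of separating elements generate the deformation rings.

Suppose that $N$ is admissible and $q^e\|N$. The lifting ring of $\rb|_{G_{\Q_q}}$ is smooth, so all lifts are isomorphic on inertia \cite[Lemma 1.3.4]{BLGGT}. The generic representations of $\GL_n(\Q_q)$ attached to lifts therefore all have the same dimension $m_q$ of vectors of principal level $q^e$. Put
\begin{equation}\label{eq:mu}
\mu=\prod_{q\mid N}m_q^{\,p}.
\end{equation}

\subsection{Auxiliary primes}
Put $W_1=\vb$, $W_2=\wedge^2\vb$ and $W_{-i}=W_i^\vee$. For $\Sigma\subset S_p$, let $H^*_\Sigma(W_i)$ be the cohomology of the Selmer complex over $F$ which imposes triviality at $S_p\setminus\Sigma$ if $i>0$, and at $\Sigma$ if $i<0$. It lies in degrees $1$ and $2$. The invariants of complex conjugation on $W_{\pm1}$ and $W_{\pm2}$ have dimensions $k$ and $k^2$. By (a), the numbers $\chi_i=\dim H^1_\Sigma(W_i)-\dim H^2_\Sigma(W_i)$ are
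\begin{equation}\label{eq:chi}
\chi_1=u,\quad\chi_2=ku,\quad\chi_{-1}=p-u,\quad\chi_{-2}=k(p-u),\qquad\text{where }u=n|\Sigma|-kp .
\end{equation}
Call a prime not dividing $Np\ell$ \emph{$m$-auxiliary} if its Frobenius in $L=F(\rb,\zeta_{p^m})$ is conjugate to $g_0$. The $W_i$ have no local cohomology at such primes, so allowing ramification there does not change $H^*_\Sigma(W_i)$.

\begin{lemma}\label{lem:TW}
For each $m\geq1$ there is a set $Q_m$, consisting of all places above a fixed number $\ge2$ of $m$-auxiliary primes, such that:
\begin{enumerate}
\item $H^1(G_{F,S},\ad\rb(1))\to\bigoplus_{v\in Q_m}H^1(G_v,\ad\rb(1))$ is injective;
\item there is $\varphi_m\in H^1(G_{F,S\cup Q_m},\F)$, locally trivial on $S$, such that $\varphi_m\cup:H^1_\Sigma(W_i)\to H^2_\Sigma(W_i)$ has maximal rank for all $i$ and $\Sigma$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The element $\gamma$ is central in $\Gal(L/F)$ and acts on $\ad\rb(1)$ by a scalar $\ne1$. So a nonzero class stays nonzero on $G_L$. Its values there span a nonzero submodule, which has nonzero image in the $g_0$-coinvariants. Apply Chebotarev's theorem.

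(2) Fix $W=W_i$ and $\Sigma$. We show that characters $\varphi$, trivial on $S$ and ramified only at auxiliary primes, give every linear map $H^1_\Sigma\to H^2_\Sigma$. A bounded number of primes then suffices, and a general $\varphi$ works once $\F$ is large, independently of $m$.

Let $\sum c_j\otimes c_j'$ be a nonzero tensor, with the $c_j\in H^1_\Sigma(W)$ independent and the $c'_j$ independent in the dual Selmer group $H^2_\Sigma(W)^*\subset H^1(W^\vee(1))$. The cocycle $\sum c_j\cup c_j'$ is everywhere locally trivial, so it equals $df$ for a cochain $f$ on $G_F$. The Poitou--Tate formula gives
\[
\textstyle\sum_j\langle\varphi\cup c_j,c_j'\rangle=\pm\sum_w\operatorname{inv}_w\big(\varphi\cup(f-f_w)\big).
\]
Here $f_w$ is the local primitive obtained from trivializations of the $c_j$ or the $c'_j$ if $w$ is auxiliary or in $S$, and is unramified otherwise.

Let $S'\supset S$ contain the ramification of $f$. If an auxiliary place $v\notin S'$ splits in the Kummer extension of $F(\zeta_p)$ cut out by $H^1(G_{F,S'},\mu_p)$, then there is a $\varphi$ ramified exactly at $v$ and trivial on $S'$. This Kummer extension is disjoint from $L$, as one sees from the action of $\gamma$. So we can fix $g\in g_0G_L$ trivial on it. For $\Fr_v$ close to $g$, the sum is a nonzero multiple of $(f-f_v)(\Fr_v)$.

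Now multiply $g$ by a commutator $[t,t']$ with $t,t'\in G_L$. This does not affect the Kummer condition, the $c_j(g)$, the $c'_j(g)$ or the value of $f_v$. It changes $f(g)$ by
\[
\pm\textstyle\sum_j\big(\langle c_j(t),c_j'(t')\rangle-\langle c_j(t'),c_j'(t)\rangle\big).
\]
The modules $W$ and $W^\vee(1)$ are absolutely irreducible, and inertia at $\ell'$ acts on them by distinct nontrivial characters. So the values of $(c_j,c'_j)_j$ on $G_L$ span the whole direct sum, and this change is nonzero for some $t,t'$. Hence no nonzero tensor is orthogonal to all $\varphi$.
\end{proof}

\subsection{The patched complex}
We use ultrapatching, as in \cite{GN} and \cite[\S6.4]{ten}. Put $\cG=\prod_mG_F$ and $\cG^1=\prod_mG_{\Q^{\rm ab}}$. Let $\Delta_v$ be the $p$-part of $(k_v^\times)^n$ for $v\in Q_m$, and let $\Delta_\lambda=(k_\lambda^\times/p)^n$. We take principal level $N$, and at $v\in Q_m\cup\{\lambda\}$ the kernel of the map from the Iwahori subgroup to $\Delta_v$. We localize at $\rb|_{G_F}$ and at $\Theta$-invariant orderings of the Frobenius eigenvalues at these places. We use $\mathrm{PGL}_n$-framings at the places above $Np$. Patching gives:
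\begin{itemize}
\item a power series ring $S_\infty$ over $\cO$ in the framing variables and the diamond variables at $Q_m$;
\item a perfect complex $C_\infty$ of $S_\infty[\Delta_\lambda\times\Gamma]$-modules, where $\Gamma=\GL_n(\cO_F/p)$;
\item the algebra $\T_\infty$ generated by $S_\infty[\Delta_\lambda]$ and the unramified Hecke operators;
\item a patched deformation ring $R_\infty$, with universal representation $r$ of $\cG$, and a map $R_\infty\to\T_\infty^{\rm red}$.
\end{itemize}
Here $C_\infty(V)$ patches the cohomology with coefficients in $V$. The only local condition in $R_\infty$ is that inertia at $\lambda$ acts through $\Delta_\lambda$. By Lemma \ref{lem:TW}(1), $R_\infty$ is formally smooth over $R^{\rm loc}[\Delta_\lambda]$, where $R^{\rm loc}=\widehat\bigotimes_{v\mid Np}R_v^\square$. Its quotient $R_\infty(\tau)$ of type $\tau$, if nonzero, is reduced, flat and equidimensional, with
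\begin{equation}\label{eq:dim}
\dim R_\infty(\tau)=\dim S_\infty-\ell_0 .
\end{equation}

Lemma \ref{lem:TW}(1) for the summand $\F(1)$ has two more consequences. First, the global units inject modulo $p$-th powers into the diamond operators, and a subgroup of finite index acts trivially on cohomology. Hence
\begin{equation}\label{eq:units}
\text{the support of $C_\infty$ in $\Spec S_\infty$ has codimension $\ge p-1$.}
\end{equation}
Second, deformations of the trivial character are smooth over the local ones at $S$. So for each $\Sigma$ there is a patched character $\Psi:\cG\to\cO[[T]]^\times$ with the following properties. It is congruent to $1+T(\varphi_m)_m$ modulo $(\varpi,T^2)$, and it is trivial on $S\setminus S_p$. At $v\in\Sigma$ it is the unramified character $\mathrm{ur}(1+T^2)$. At $v\in S_p\setminus\Sigma$ it is $\mathrm{ur}(1+T^2)\langle\epsilon\rangle^{-n-1}$.

For a complete local ring $B$, let $\widehat B$ be the completion of $B[[T]]$ at the prime $\m_B[[T]]$. It is faithfully flat over $B$, with residue field $\F((T))$. Fix a lattice $V$ in an irreducible representation of $\Gamma$, belonging to the tame type $\tau$. Put
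\[
\widehat S=\widehat{S_\infty},\qquad \widehat R=\widehat{R_\infty(\tau)},\qquad \widehat C=C_\infty(V)\otimes_{S_\infty}\widehat S,\qquad \varrho=r\otimes\epsilon\Psi .
\]

\subsection{Hilbert--Siegel varieties}\label{sec:siegel}
Fix $\Sigma\subset S_p$ with $0<s=|\Sigma|<p$. Let $\widetilde X_m$ be the locally symmetric space for $\Sp_{2n}/F$ with principal level $N$, Siegel parahoric level at $p$, and the analogous level with quotient $\Delta_v$ at $Q_m\cup\{\lambda\}$. It is a variety of dimension $d$ over $\Q^{\rm ab}$. Let $\iota$ be transpose-inverse on the Siegel Levi $\GL_n$. The coefficient system is $V$, with the action of the factor at $v$ composed with $\iota$ if $v\in\Sigma$, and twisted by the Teichm\"uller lift of $\det^{n+1}$ otherwise.

Let $U_v$ be the Hecke operator of $\mathrm{diag}(p1_n,p^{-1}1_n)$ at $v\in S_p$. Localize at the eigensystem $\bar\br$, and at the eigenvalue of $U_v$ given by the central character of the $\GL_n$-eigensystem $\rb$, evaluated at $p^{-1}$ if $v\in\Sigma$ and at $p$ otherwise. This eigenvalue is $\det\vb(\phi_v)^{\pm1}$. Let $H^d_!$ be the image of $H^d_c\to H^d$, and let $\T^\Sigma_m$ be the algebra of unramified Hecke and diamond operators on it.

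Patch $R\Gamma_c[d]$, $R\Gamma[d]$ and $\T_m^\Sigma$, and adjoin $T$. Then complete at the $\F[[T]]$-valued eigensystem obtained by replacing $\rb$ with $\rb\otimes\Psi$. Call the results $D_c$, $D$ and $\widehat\T^\Sigma$. Twisting the diamond operators by $\Psi$, we regard them as objects over $\widehat S$. Put $H=H^0(D)$. Let $\nu$ be the index of the Siegel parabolic in $\Sp_{2n}(\cO_F/N)$.

\begin{prop}\label{prop:boundary}
\begin{enumerate}
\item $D_c$ has amplitude in degrees $\le0$, and $D$ in degrees $\ge0$.
\item There is an exact triangle
\begin{equation}\label{eq:tri}
D_c\to D\to\widehat C^{\,\nu}[s\delta]\oplus\widehat C^{\,\nu}[(p-s)\delta].
\end{equation}
Unramified Hecke operators act on the third term by the rule $r\mapsto\varrho\oplus1\oplus\varrho^\vee$. The group $\cG^1$ acts on the triangle, and unipotently on the third term.
\item The Hecke action on $H$ factors through $\widehat\T^\Sigma$. Relations among Hecke and Galois operators which hold on every $H_!^d$ hold on $H$.
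\end{enumerate}
\end{prop}
\begin{proof}
(1) The main theorem of \cite{YZ} applies to Shimura varieties of abelian type when $p$ exceeds the Coxeter number. It says that, at a generic eigensystem at an odd unramified prime, $H^i(\overline\F_p)=0$ for $i<d$ and $H^i_c(\overline\F_p)=0$ for $i>d$. Genericity is (d). Hochschild--Serre gives the result for our coefficients.

(2) Eigensystems on each Levi subgroup have Galois representations \cite{Sch}. Since $\vb$ is irreducible and not self-dual, only the Siegel stratum of the Borel--Serre boundary contributes, and its cohomology agrees with its compactly supported cohomology (compare \cite[\S2.4]{ten}). With torsion coefficients and at infinite level, this is the unnormalized induction of the cohomology of $Y_F$. Two eigensystems of $\GL_n$ contribute. If $\pi$ is the complex localized at $\rb$, the other gives $\pi'=\pi^\iota\otimes(\epsilon^{n+1}\circ\det)$.

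At the places above $N$, induction contributes $\nu$ copies. At $Q_m\cup\{\lambda\}$, the ordering of the distinct Frobenius eigenvalues selects one term in the geometric lemma.

At $v\in S_p$, there are $n+1$ double cosets for the parabolic and the parahoric, and $U_v$ is triangular with respect to them. We use the usual computation of ordinary parts on the two extreme cells (compare \cite[\S5.3]{ten} and \cite[\S2]{CN}). The open cell gives $\pi^\iota$. On the closed cell, $U_v$ acts on the $j$-th cohomology of the unipotent radical $\Z_p^\delta$ by $p^{2(\delta-j)}$. Only $j=\delta$ survives, giving $\pi\otimes(\epsilon^{-n-1}\circ\det)[-\delta]$.

Twisting $\pi$ by an unramified character $\chi\circ\det$ multiplies $U_v$ on the $i$-th double coset by $\chi(p)^{n-2i}$. So at our $\F[[T]]$-point the eigenvalues on that coset lie in $\overline\F\cdot(1+T^2)^{\pm(n-2i)}$, with a sign independent of $i$. Only one extreme cell survives completion. For $\pi$ it is the open cell at $\Sigma$ and the closed cell elsewhere, and for $\pi'$ it is the reverse.

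In both cases we obtain the cohomology of $\pi$ with coefficients $V\otimes\prod_{v\notin\Sigma}\langle\det\rangle^{-n-1}$. The shifts are $(p-s)\delta$ and $s\delta$. Cup product with $\Psi\circ\det$ identifies the patched complex with $\widehat C$. This gives \eqref{eq:tri}.

Finally, the localized boundary cohomology is computed by the stalks at the zero-dimensional cusps of the minimal compactification. By Pink's theorem \cite{Pink}, $G_{\Q^{\rm ab}}$ acts trivially on their cohomology at principal levels. So it acts unipotently, with bounded exponent, at all levels.

(3) By (1), $H$ is torsion-free and $H^d_c$ commutes with base change. So relations on the groups $H^d_!$ pass to the image of $H^0(D_c)\to H$. The cokernel of this map is torsion by \eqref{eq:units}.
\end{proof}

Interior cohomology comes from discrete automorphic representations $\Pi$, so $\T_m^\Sigma$ is reduced and flat. Each $\Pi$ has a representation $\br_\Pi:G_F\to\SO_{2n+1}(\overline\Q_p)$ compatible with the local parameters of its transfer to $\GL_{2n+1}$, by \cite{Art,BC11,BLGGT,Car}. We also use that semisimplified local parameters are compatible with parabolic induction \cite{Xu}.

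\begin{lemma}\label{lem:cusp}
Let $\Pi$ contribute to $H^d_!$. For $v\in S$, decompose $\br_\Pi=\varrho_v\oplus1\oplus\varrho_v^\vee$ according to the residual eigenvalues of $\phi_v$.
\begin{enumerate}
\item For $v\nmid p$ the decomposition is $G_v$-stable. At $Q_m\cup\{\lambda\}$, the representation is a sum of characters, given on inertia by the diamond operators.
\item The subspace $\varrho_v$ is $G_v$-stable if $v\in\Sigma$, and $\varrho_v^\vee$ is if $v\in S_p\setminus\Sigma$. In both cases the subquotient $\varrho_v$, twisted by $(\epsilon\Psi|_{T=0})^{-1}$, is potentially semistable of type $(\eta,\tau_v)$.
\item Suppose that $N$ is admissible and $V(\tau)$ is irreducible. Then the eigenspace of $\Pi$ in $H^d_![1/p]$ is a sum of at most $2^{np}$ copies of one irreducible module, of dimension $\nu\mu$, for the Hecke algebra at $N$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) This follows from (a), (c) and local-global compatibility.

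(2) The Jacquet module of $\Pi_v$ has a constituent containing the given type, on which $U_v$ is a unit. This gives $n$ Frobenius eigenvalues whose total slope is the extreme one allowed by the Hodge--Tate weights $-n,\dots,n$. The Newton and Hodge polygons therefore meet at a vertex. So these eigenvalues span a subrepresentation with weights $1,\dots,n$ and with the inertial type of that constituent. Its determinant at $\phi_v$ is determined by $U_v$, and (b) identifies it with $\varrho_v$ or $\varrho_v^\vee$. The stated type follows from the definitions of the coefficient system and of $\Psi$.

(3) Given $\bar\br$, the Arthur parameter is either cuspidal or the sum of a cuspidal parameter of dimension $2n$ and a quadratic character. In the second case the character is residually trivial, but equals $\mathrm{sgn}^n$ at infinity. This is impossible. So the parameter is cuspidal, and tempered by \cite{Car}. Each member of its packet occurs once, and the discrete series contribute $2^{np}$ dimensions.

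At $v\in S\cup Q_m$, the local parameter has the form $\phi\oplus1\oplus\phi^\vee$ with $\phi$, $1$ and $\phi^\vee$ disjoint. (At $v\mid p$, monodromy between the blocks would make $\epsilon$ a constituent of the subrepresentation in (2), contrary to (a).) So the local packet is a single irreducible induced representation. The places above $N$ contribute $\nu\mu$. At $v\mid p$, one constituent of the Jacquet module has the extreme slope, and it contains the type once. The other places contribute one dimension.
\end{proof}

\subsection{The cuspidal Hecke algebra}
Grade the matrix entries of $\SO_{2n+1}$ by the central cocharacter of the Levi $\GL_n$. The degree $i\ne0$ part of the Lie algebra is then $W_i$.

\begin{prop}\label{prop:graded}
Suppose $\widehat\T^\Sigma\neq0$. There are a graded ring $\cA$ with $\cA_0=\widehat\T^\Sigma$, a homomorphism $\br:\cG\to\SO_{2n+1}(\cA)$ with homogeneous entries and the expected characteristic polynomials, and a graded surjection
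\[
\widehat R\{x,y\}\to\cA
\]
with $\max(\chi_i,0)$ variables of degree $i$. Modulo the variables, $\br\cong\varrho\oplus1\oplus\varrho^\vee$. Let $\mathfrak y$ be a prime of $\cA_0$.
\begin{enumerate}
\item If the trace of $\br$ at $\mathfrak y$ is that of a sum of deformations of the three blocks, then $\mathfrak y\supset I$.
\item If $\cA_1\cA_{-1}\not\subset\mathfrak y$, then $\br$ is absolutely irreducible at $\mathfrak y$.
\end{enumerate}
\end{prop}
\begin{proof}
We first work at level $m$. Write each $\br_\Pi$ in a hyperbolic eigenbasis for $g_0$, indexed by $-n,\dots,n$, with the positive indices belonging to $\vb$. The entries satisfy $a_{ij}(g)=a_{-j,-i}(g^{-1})$. A cyclic product $a_{i_1i_2}(g_1)\cdots a_{i_ri_1}(g_r)$ is a trace, since the projectors to the eigenlines are polynomials in $g_0$. So it lies in $\T^\Sigma_m$. After applying the symmetry to some factors, every monomial of weight $0$ for the diagonal torus is a product of cyclic ones.

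As $\vb$ is irreducible, we can rescale the bases so that $a_{1i}(g_i)=1$ and $a_{i1}(g_i')\in(\T^\Sigma_m)^\times$ for $2\le i\le n$ and fixed elements $g_i,g'_i$. Every monomial of degree $0$ is then a unit times a product of cyclic ones. Let $\cA^{(m)}\subset\prod_\Pi\overline\Q_p[t^{\pm1}]$ be generated over $\T^\Sigma_m$ by the elements $a_{ij}(g)t^{\deg a_{ij}}$. Its degree $0$ part is $\T^\Sigma_m$.

Cyclic products which meet two blocks vanish on a direct sum, which gives (1). In case (2), some nonzero cyclic product joins the index $0$ to another block, and by symmetry to both. The graph of nonzero entries is then strongly connected, which gives irreducibility. These arguments apply equally after patching.

Modulo elements of nonzero degree, $\br$ is block diagonal and the traces of its first block generate the ring. The projectors for $\phi_v$ are defined over $\cA^{(m)}$, so the flags of Lemma \ref{lem:cusp} are too. The subquotient $\varrho_v$ is free on generators of a single degree, so its matrices have entries in $\T_m^\Sigma$.

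For $i\ne0$, let $J_i$ be the quotient of $\cA^{(m)}_i$ by products of two elements of nonzero degree. It vanishes unless $|i|\le2$. Let $B$ be an Artinian algebra over the block diagonal quotient. A linear map $J_i\to B$ gives a first order deformation of $\br$, hence a cocycle with values in the corresponding deformation of $W_i$. This cocycle vanishes at $g_0$, and $g_0-1$ is invertible on $W_i$. So its class determines the map. By the flags, the class lies in $H^1_\Sigma$.

Taking $B=\F$ bounds the number of generators of $\cA^{(m)}$ independently of $m$, so these rings can be patched. Adjoining $T$ and completing gives $\cA$. Now take $B=\F[T]/T^j$ and the module $W_i\otimes\Psi^i$. Its Selmer complex has a minimal model in degrees $1$ and $2$ whose differential is $\pm iT\varphi_m\cup$ modulo $T^2$. By Lemma \ref{lem:TW}(2), its $H^1$ has length at most $j\max(\chi_i,0)+O(1)$. Letting $j$ grow, we see that $J_i$ needs at most $\max(\chi_i,0)$ generators after completion.

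Finally, $\widehat R$ surjects onto the block diagonal quotient of $\cA$. On the local deformation rings this map lifts to $\cA_0$, by means of the $\varrho_v$ and Lemma \ref{lem:cusp}. By formal smoothness the whole map lifts. Nakayama's lemma gives the surjection.
\end{proof}

\subsection{Concentration and multiplicity one}

\begin{thm}\label{thm:conc}
\begin{enumerate}
\item $C_\infty(V)$ is supported on $R_\infty(\tau)$, and $R_\infty\to\T_\infty^{\rm red}$ is surjective.
\item For every finitely generated $\cO[\Gamma]$-module $V'$, the complex $C_\infty(V')$ has a single cohomology group $M(V')$, in degree $q_0+\ell_0$. For a Serre weight $\sigma$, the module $M(\sigma)$ is zero or Cohen--Macaulay of dimension $\dim S_\infty-\ell_0-1$.
\item $M(V)$ is an MCM $R_\infty(\tau)$-module, flat over $\cO[\Delta_\lambda]$. Traces of separating Frobenius elements act by the corresponding Hecke operators.
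\item If $N$ is admissible and $V(\tau)$ is irreducible, then $M(V)$ has rank $0$ or $\mu$ on each component of $R_\infty(\tau)$.
\end{enumerate}
\end{thm}
\begin{proof}
\emph{Step 1: congruences.} Complete $\widehat C$ at a prime $\mathfrak y$ of its Hecke algebra. By \eqref{eq:units} and the acyclicity lemma, any indecomposable summand has amplitude $[i,j]\subset[0,d-1]$ with $j-i\ge p-1\ge5\delta$. Choose $s$ with $i<s\delta\le j$, and $\Sigma$ of size $s$. We claim that $H_{\mathfrak y}\neq0$.

Otherwise $D_c\to D$ is zero at $\mathfrak y$, by Proposition \ref{prop:boundary}(1). Its cone is then a sum of a complex of amplitude $\ge0$ and one of amplitude $\le-1$. But by \eqref{eq:tri} the cone has an indecomposable summand whose amplitude contains $-1$ and $0$. This contradicts the Krull--Schmidt theorem.

Thus $\mathfrak y$ gives a prime of $\widehat\T^\Sigma$, and this prime contains $I$ by Proposition \ref{prop:graded}(1). So $r$ has type $\tau$ at $\mathfrak y$, and the diamond operators are given by inertia. As $\cO[\Gamma]$ is filtered by lattices in irreducible representations, (1) follows. In particular $\widehat C$ is supported in codimension $\ge\ell_0$.

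\emph{Step 2: the choice of $\Sigma$.} Assume $\widehat C\ne0$, and let $j$ be the top of its amplitude. Whenever $H\ne0$, it is torsion-free, so $\dim\widehat\T^\Sigma\ge\dim\widehat S>\dim\widehat R$. By Proposition \ref{prop:graded} there must be variables of both signs. Hence $0<u<p$.

Apply Step 1 at the closed point, to a summand reaching degree $j$. It gives at least five consecutive values of $s$ with $0<u<p$. Since $s\delta=q_0+u(k+1)$, the largest of them shows that $j\le q_0+\ell_0+\delta$. Fix $s$ to be the middle one of five. As $u$ moves in steps of $n$, we have $\min(u,p-u)>2n$. By \eqref{eq:tri}, $D$ has amplitude in $[0,j']$, where
\begin{equation}\label{eq:top}
j'=j-q_0-(k+1)\min(u,p-u),\qquad 1\le j'\le\ell_0-2,\qquad H^{j'}(D)\cong H^j(\widehat C)^\nu .
\end{equation}

Outside codimension $\ell_0$, the complex $D$ agrees with $D_c$ and so is a vector bundle in degree $0$. By the acyclicity lemma its dual resolves a module of projective dimension $\le\ell_0-2$, which is reflexive. Therefore $H$ is reflexive, and
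\begin{equation}\label{eq:ext}
H^i(D)=\Ext^i_{\widehat S}(H^*,\widehat S),\qquad H^*=\Hom_{\widehat S}(H,\widehat S).
\end{equation}

Choose a regular subring $R_0\subset\widehat R$ over which $\widehat R$ is finite, and put $A=R_0\{x,y\}$. By \eqref{eq:chi},
\[
\alpha=u(k+1),\qquad\beta=(p-u)(k+1),\qquad c=\ell_0,\qquad a+b=np .
\]
By \eqref{eq:dim}, $\dim A_0=\dim\widehat S$. So $H$ is reflexive over $A_0$, and its support is a union of components of the reduced ring $\widehat R\{x,y\}_0$.

\emph{Step 3: the Galois action.} The conjugates of $\br$ under $\Theta$ define $\rho:\cG\to\mathbf G(\cA)$. Let $\mathfrak y$ have height $\le1$ in the support of $H$. We claim that $\rho$ has dense image at $\mathfrak y$. Since $\cA_1\cA_{-1}\not\subset\mathfrak y$, each conjugate of $\br$ is irreducible. An inertia generator at an auxiliary rational prime maps to an element of a maximal torus, whose $np$ coordinates are independent diamond variables. A multiplicative relation among them defines a divisor, and relations at two different primes define a locus of codimension $2$. So the closure of the image contains a maximal torus, and Lemma \ref{lem:spin}(1) proves the claim. Since $\mathbf G$ is perfect, $\cG^1$ and its commutator subgroup also have dense image.

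At a good prime $q$ split in $F$, Frobenius on $H^d_!$ satisfies the Hecke polynomial of the Hilbert--Siegel variety \cite{Wed,Wu}. This is the characteristic polynomial of $q^{d/2}$ times the Satake parameter on $\Spin$. Take $q\equiv1$ modulo the level, square the roots, and apply Chebotarev's theorem and Proposition \ref{prop:boundary}(3). We find that $\cG^1$ satisfies the hypothesis of Lemma \ref{lem:spin}(2) at each generic point of $H$.

As $H$ is torsion-free, commutators in $\cG^1$ act on $H$ through the $\cA_0$-algebra that they generate in $\End_\cA(\Spin\otimes\cA)_0$. By density and Nakayama's lemma, this is the whole endomorphism algebra at all primes of height $\le1$. On an open set containing these primes, $\Spec\cA\to\Spec\cA_0$ is also a $\mathbb G_m$-torsor. There Morita equivalence gives $H=(\Spin\otimes\cN)_0$ for a graded module $\cN$. Extend $\cN$ to a graded $\cA$-module which is reflexive over $A$. The equality extends because both sides are reflexive.

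The representation $\Spin$ has $np+1$ consecutive degrees, and the two extreme pieces are lines. Since $a+b=np$, we may shift the gradings so that
\begin{equation}\label{eq:H}
H=\bigoplus_{i=-a}^{b}\Spin_{-i}\otimes\cN_i .
\end{equation}

Take a product of commutators $g\in G_{\Q^{\rm ab}}$ with $\rb(g)$ diagonal and not scalar. Since $g$ is unipotent on the boundary, the summands of $D_c$ and $D$ on which $g-1$ is invertible agree. So this summand of $H$ is free over $\widehat S$. Residually, each non-extreme piece of $\Spin$ contains a tensor product of exterior powers of conjugates of $\vb$, one of which is neither $\wedge^0$ nor $\wedge^n$. So $g$ has an eigenvalue $\ne1$ on it. Thus for $-a<i<b$, the module $\cN_i$ is a summand of a free $\widehat S$-module, and is MCM. By Lemma \ref{lem:window}, $\cN\cong A^e$.

\emph{Step 4: the boundary.} By local duality we may compute \eqref{eq:ext} over $A_0$, with values in $\Omega$. Note that $\alpha\neq\beta$, as $p$ is odd. Lemma \ref{lem:ext} and \eqref{eq:H} give $j'=\max(\alpha,\beta)-1$, together with an isomorphism
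\begin{equation}\label{eq:M}
H^j(\widehat C)^\nu\cong H^{j'}(D)\cong\cN/(x,y)\cN .
\end{equation}
The second map is natural in the free module $\cN$, so it is $\cA_0$-linear. By \eqref{eq:top}, $j=q_0+\ell_0$.

The highest nonzero cohomology functor is right exact, and each Serre weight $\sigma$ is a quotient of some lattice $V$. So at principal level $N$ we have $H^i(Y_F,\sigma)_{\rb}=0$ for $i>q_0+\ell_0$. Poincar\'e duality and $\iota$ make this group dual to $H^{d-1-i}(Y_F,\sigma)_{\rb}$, so it also vanishes for $i<q_0$. Hence $C_\infty(V)$ and $C_\infty(\sigma)$ have amplitude in $[q_0,q_0+\ell_0]$, over $S_\infty[\Delta_\lambda]$ and its reduction respectively.

The acyclicity lemma now gives (2) and the Cohen--Macaulay property in (3). It applies equally after the derived tensor product with $\F$ over $\cO[\Delta_\lambda]$, which gives flatness.

By \eqref{eq:M}, $I$ kills $M(V)\otimes\widehat S$, so the symplectic Hecke algebra acts there through $\widehat R$. At a separating Frobenius element, the factorization of the Hecke polynomial into three blocks is unique by Hensel's lemma. So the $\GL_n$-Hecke operator equals the trace. These traces and the framing variables generate a dense subring of $R_\infty(\tau)$, which therefore preserves $M(V)$. This proves (3).

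\emph{Step 5: the rank.} By \eqref{eq:H} and \eqref{eq:M}, we must show that $H$ has rank $2^{np}\nu\mu$ at each generic point of its support. Before twisting and completion, this point lies on a component of the patched Hecke algebra which dominates $S_\infty$. So it specializes to a characteristic $0$ point $\mathfrak y$ above the augmentation, that is, to an eigensystem in $H^d_c$ without auxiliary level.

If $\mathfrak y$ occurred in the boundary, it would be block diagonal, as in Proposition \ref{prop:graded}(1). The determinant of its first block would be a character of $G_{F,S}$ with different Hodge--Tate weights on $\Sigma$ and on $S_p\setminus\Sigma$. A totally real field has no such character. So the eigenspace of $\mathfrak y$ is interior, and Lemma \ref{lem:cusp}(3) describes it.

The generic fibre $\Spin\otimes E$ specializes to a quotient of that eigenspace, compatibly with the Hecke algebra at $N$. Hence $\dim E\le\nu\mu$. That algebra commutes with Galois, so it acts on $E$, and each constituent has dimension divisible by $\nu\mu$. Thus $\dim E=\nu\mu$.
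\end{proof}

\section{Cohomology of arithmetic locally symmetric spaces over $\Q$}

\subsection{Setup}
We keep the notation of \S\ref{sec:patch}. The group $\Theta$ acts on $R_\infty$ and $S_\infty$. To make the framings equivariant, choose them at one place above each prime dividing $Np$ and transport them by $\Theta$. For a Serre weight $\sigma$ of $\GL_n(\F_p)$, the group $\Theta$ acts on $M(\sigma^{\otimes p})$. The action is $R_\infty$-semilinear by Theorem \ref{thm:conc}(3).

Let $K$ be principal level $N$, possibly with Iwahori level at $Q_m\cup\{\lambda\}$. By Hilbert's Theorem 90, the fixed locus $Y_F(K)^\Theta$ is a disjoint union of spaces $Y_\Q(K_i)$ indexed by $H^1(\Theta,K_\lambda)$. The $K_i$ agree with $K^\Theta$ away from $\ell$, and one of them is $K^\Theta$ (see \cite[\S5]{TV}).

\begin{lemma}\label{lem:smith}
The Tate cohomology of $\Theta$ on $R\Gamma(Y_F(K),\sigma^{\otimes p})_{\rb}$ is nonzero if and only if $\rb$ occurs in $H^*(Y_F(K)^\Theta,\sigma)$.
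\end{lemma}
\begin{proof}
Tate cohomology is computed on the fixed locus. At a split prime, the norm of a Hecke operator acts there as the corresponding operator over $\Q$ \cite[\S4]{TV}. Eigenvalues are thereby raised to the $p$-th power, which is harmless since $\sigma$ is defined over $\F_p$. The split primes determine $\rb|_{G_F}$, and hence $\rb$, because $\Theta$ is a $p$-group. So there is a spectral sequence converging to our Tate cohomology with
\[
E_2^{ij}=H^i(Y_F(K)^\Theta,\sigma)_{\rb^{(p)}}\otimes\widehat H^j(\Theta,\F).
\]
On the fixed locus, the normalizer of $\Theta$ in the symmetric group acts on $\sigma^{\otimes p}$. So $\F_p^\times$ acts on the spectral sequence, with weight $\lceil j/2\rceil$ on row $j$. There are at most $\delta<p$ columns, so no differential leaves an odd row. If $E_2\ne0$, its first nonzero column therefore survives in the odd rows.
\end{proof}

\begin{lemma}\label{lem:linear}
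Some $\Theta$-stable subset of $\m_{R_\infty}$ is a basis of the cotangent space of $R_\infty$ relative to $R^{\rm loc}$.
\end{lemma}
\begin{proof}
Choose a uniformizer of $F_\lambda$ which is a norm from $F_2$. Let $t_1,\dots,t_n$ be the values at it of the characters in $r|_{G_\lambda}$, minus the Teichm\"uller lifts of their reductions. They are independent in the cotangent space by Lemma \ref{lem:TW}(1). They are invariant because $\ell\equiv1\pmod{p^2}$. Let $Z$ be the subspace of the relative tangent space on which they vanish.

With $\GL_n$-framings in place of $\mathrm{PGL}_n$-framings, $Z$ becomes $H^1$ of a Selmer complex for $\ad\rb$. Its local conditions are $0$ above $Np$, the complex $\tau_{\le1}R\Gamma(G_v,\ad\rb)$ at $Q_m$, and $\tau_{\le1}R\Gamma(\Gal(F_2/F),\F)^n$ at $\lambda$. These are perfect over $\F[\Theta]$. At $Q_m$ this is because the sum is induced, and at $\lambda$ because $\Gal(F_2/\Q)$ is a nonsplit extension. The global and local Galois cohomology complexes are perfect too, since the Galois groups over $\Q$ have finite $p$-cohomological dimension. By Lemma \ref{lem:TW}(1) and Poitou--Tate duality, the Selmer complex has only $H^1$. So this $H^1$ is free over $\F[\Theta]$.

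Now $Z$ is its quotient by $\F^{\{v\mid Np\}}/\F$. Thus $Z$ is stably isomorphic to $\F$, so it is the sum of $\F$ and a free module. Twisting by a character of $\Gal(F_2/F)$ gives an invariant vector in $Z$. If $g$ generates tame inertia at $\lambda$, then $t_0=\det r(g)-1$ is an invariant function which is nonzero on this vector. So the kernel of $t_0$ on $Z$ is free. Complete $t_0,\dots,t_n$ to a basis by adding free $\Theta$-orbits.
\end{proof}

\subsection{The main result}

\begin{thm}\label{thm:main}
Let $n\ge3$ be odd, $p>2n^3$, and $P$ as in Theorem \ref{thm:LL}. Let $\rb:G_\Q\to\GL_n(\overline\F_p)$ have large image, with $\bar\rho=\rb|_{G_{\Q_p}}$ tame and $P$-generic. Then
\begin{enumerate}
\item $W(\rb)\subset W^?(\bar\rho)$; and
\item if $\rb$ occurs in some Serre weight at an admissible level, then $W(\rb)=W^?(\bar\rho)$.
\end{enumerate}
\end{thm}
\begin{proof}
(1) Suppose that $\rb$ occurs in weight $\sigma_0$ and level $N$, and make the choices of \S\ref{sec:setup}. By Lemma \ref{lem:smith}, $M(\sigma_0^{\otimes p})\ne0$. By Theorem \ref{thm:conc}(1), $C_\infty$ satisfies the axioms of \cite{LL}. Theorem \ref{thm:LL}(3) gives $\sigma_0\in W^?(\bar\rho)$.

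(2) Now let $N$ be admissible. We first arrange that $p\nmid\mu$. By \cite[Theorems 1.4 and 1.6]{HV}, for large $e$ the number $m_q$ is an integral polynomial in $q^{e-1}$ of degree $n(n-1)/2$. Its leading coefficient is the number of complete flags in $\F_q^n$. As $q$ has order $>n^2$ modulo $p$, this coefficient is prime to $p$, and so is $m_q$ for some arbitrarily large $e$. Raise the exponents in $N$ accordingly.

Next we obtain all weights over $F$. The functor $M$ is exact and nonzero, so $M(V)\ne0$ for a lattice $V$ in some $V(\tau)$. Its support contains a component of $R_\infty(\tau)$. By Theorem \ref{thm:LL}(1) and (2), this component contains a prime coming from an outer factor $\sigma'$, and $M(\sigma')$ is nonzero there. Since the cohomology lies in one degree, the Euler characteristic is nonzero. Theorem \ref{thm:LL}(4) gives $M(\sigma^{\otimes p})\ne0$ for all $\sigma\in W^?(\bar\rho)$.

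It remains to descend. Fix $\sigma\in W^?(\bar\rho)$, a type $\tau_0$ for $\Q_p$ with outer factor $\sigma$, and a lattice $V_0\subset V(\tau_0)$ with quotient $\sigma$. Put $\tau=(\tau_0,\dots,\tau_0)$ and $V=V_0^{\otimes p}$. Let $z_1,\dots,z_n$ be the standard generators of the augmentation ideal of $\cO[\Delta_\lambda]$; they are $\Theta$-invariant. The lifting rings at $N$ are smooth, so $R_\infty(\tau)/(z)$ is a domain. By Theorem \ref{thm:conc}, $M(V)/(z)$ is an MCM module of rank $\mu$ over it.

Choose an $\F[[t]]$-point of $R^{\tau_0}/\varpi$ whose generic point is a regular point of a component coming from $\sigma$. Lemma \ref{lem:TW}(1) also kills the dual Selmer group over $\Q$. So this point extends to a patched framed deformation of $\rb$ over $\Q$, unramified at $\ell$. Restricting to $F$ gives a $\Theta$-invariant map $\xi:R_\infty(\tau)\to\F[[t]]$.

Let $R_\xi$ be the completion of $(R_\infty(\tau)/\varpi)[[t]]$ at the kernel of the induced map to $\F[[t]]$, and put $\kappa=\F((t))$. Then $R_\xi/(z)$ is regular, and $R_\xi$ is flat over $\kappa[z]/(z_i^p)$. The local deformation rings above $Np$ contribute the $p$-th tensor power of a power series ring over $\kappa$, whose factors are permuted by $\Theta$. Together with Lemma \ref{lem:linear}, this gives an equivariant surjection $\kappa[[X]]\to R_\xi$ with $\dim X=\dim R_\xi+n$.

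The module $M_\xi=M(V)\otimes R_\xi$ is flat over $\kappa[z]/(z_i^p)$, and modulo $(z)$ it is MCM over a regular ring. So it is free over $R_\xi$, of rank $\mu$. Only one component of the special fibre passes through this point, and it comes from $\sigma^{\otimes p}$. The modules of the other Jordan--H\"older factors of $V/\varpi$ are supported on other components, by Theorems \ref{thm:conc}(2) and \ref{thm:LL}(2). Hence $M_\xi=M(\sigma^{\otimes p})\otimes R_\xi$.

Suppose that $\sigma\notin W(\rb)$. By Lemma \ref{lem:smith}, the localized complex with coefficients $\sigma^{\otimes p}$ and Iwahori level at $Q_m\cup\{\lambda\}$ is perfect over $\F[\Theta]$. On the cover with group $\Delta_{Q_m}=\prod_{v\in Q_m}\Delta_v$, the complex therefore has bounded hypercohomology for the $p$-group $\Delta_{Q_m}\rtimes\Theta$. So it is perfect over the group ring, with minimal model of size bounded independently of $m$.

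Patching these complexes gives a finite free resolution of $M(\sigma^{\otimes p})/(z)$ over $(S_\infty/\varpi)\rtimes\Theta$. So this module has no Tate cohomology. Neither has $M_\xi/(z)$, which is obtained from it by a flat base change of the ring of invariants. Thus $M_\xi/(z)$ is free over $\kappa[\Theta]$, and Lemma \ref{lem:rank} gives $p\mid\mu$. This contradiction shows that $\sigma\in W(\rb)$.
\end{proof}

\end{document}
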